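\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\pD}{{}^{\mathrm p}D}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Frac}{Frac}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
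\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Prime Values of Polynomials on Quaternion Groups over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a congruence subgroup of $\SL_2(\F_q[t])$, or of the norm one group of a quaternion algebra over $\F_q(t)$ that splits at infinity. Given arbitrary irreducible polynomial functions on $\Gamma$, of total degree $d$, we count with a power saving the elements of $\Gamma$ of a given norm at which all of them are prime. The field $\F_q$ is fixed, of characteristic greater than $3d+1$, and large in terms of $d$ alone; prime fields are allowed. This proves the function field analog of the Bourgain--Gamburd--Sarnak conjecture for these groups.

The main ingredient is a vanishing theorem, in a linear range of degrees, for the cohomology of spaces of polynomial matrices with sign coefficients. Its proof combines Artin vanishing, a product formula for nearby cycles, and a contraction of the boundary divisors along which that formula is unavailable.
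\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cohomological Vanishing}

A sum of the M\"obius function over an algebraic family of polynomials is a trace of Frobenius on the cohomology of the family with sign coefficients. Suppose that the family has dimension proportional to $n$ and Betti numbers at most exponential in $n$. To save a power for every large fixed $q$, it is then enough to show that the cohomology vanishes in a range of top degrees proportional to $n$.

We do this for the divisors of the values of a polynomial on $\SL_2$. Write $\sgn$ for the sign local system on the squarefree monic polynomials of degree $m$, extended by zero to all monic polynomials of degree $m$. The following is a case of Theorem~\ref{th:vanishing}.

\begin{thm}\label{th:sampler}
Let $k=\overline{\F}_p$, and let $F$ be a squarefree function of degree $d$ on $\SL_2$ over $k(t)$, with coefficients in $k[t]$ and with $p>3d+1$. Fix a congruence class, to a sufficiently divisible modulus, on which $F$ is never $0$. Let $X$ be the variety of pairs $(\gamma,A)$, where $\gamma\in\SL_2(k[t])$ has degree $n$ and lies in this class, and $A$ is a monic divisor of $F(\gamma)$ of degree $m$ prime to the modulus. Then
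\[
H^i_c(X,\sgn(A))=0\qquad\text{for}\qquad i>4n-c\min(m,n)+O(1),
\]
where $c>0$ depends only on $d$.
\end{thm}

The variety $X$ has dimension at most $2n+3$. We assume nothing about the singularities of the hypersurface $F=0$ or about how it meets infinity.

\subsection{Arithmetic Applications}

Put $K=\F_q(t)$ and $K_\infty=\F_q((1/t))$. Let $\mathfrak B$ be a quaternion algebra over $K$, possibly $\Mat_2(K)$, with a fixed isomorphism $\mathfrak B\otimes K_\infty\cong\Mat_2(K_\infty)$. Let $G$ be the algebraic group of elements of reduced norm $1$. Let $\mathfrak O\subset\mathfrak B$ be an $\F_q[t]$-order, and let $\Gamma$ be a congruence subgroup of $\mathfrak O^1=\mathfrak O\cap G(K)$. We write $\|\gamma\|$ for the largest absolute value of an entry of $\gamma\in\Mat_2(K_\infty)$, and put
\[
\Gamma_n=\{\gamma\in\Gamma:\|\gamma\|=q^n\}.
\]
The size of $\Gamma_n$ is asymptotic to a positive multiple of $q^{2n}$.

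The ring $K[G]$ has unique factorization. The degree of an element of $K[G]$ is the least degree of a polynomial on $\mathfrak B$ representing it. Let $F_1,\dots,F_r\in K[G]$ be irreducible and pairwise nonproportional, with $F_i(\Gamma)\subset\F_q[t]$, and let $d$ be the degree of $F=F_1\cdots F_r$. Let $\theta(z)$ be the proportion of $\gamma\in\Gamma$ for which $F(\gamma)$ has no prime factor of degree at most $z$; this is a congruence condition on $\gamma$. The singular series is
\[
\mathfrak S=\lim_{z\to\infty}\theta(z)\prod_{\deg P\le z}\left(1-\frac1{|P|}\right)^{-r},
\]
where $P$ runs over monic irreducible polynomials and $|P|=q^{\deg P}$. We will see that the limit exists, and that it is positive if $F$ is \emph{primitive}, meaning that $\theta(z)>0$ for all $z$.

\begin{thm}\label{th:main}
For every $d$ there is a $q_0(d)$ with the following property. If $q\ge q_0(d)$ and $\F_q$ has characteristic $p>3d+1$, then as $n\to\infty$
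\[
\sum_{\substack{\gamma\in\Gamma_n\\ F_1(\gamma),\dots,F_r(\gamma)\ \mathrm{irreducible}}}\ \prod_{i=1}^r\deg F_i(\gamma)=\mathfrak S\cdot\#\Gamma_n+O\big(q^{(2-\delta)n}\big),\qquad \delta=10^{-8}d^{-4}.
\]
\end{thm}

The implied constant depends on all the data, but $q_0(d)$ depends neither on $\Gamma$ nor on the coefficients of $F$.

\begin{cor}\label{co:BGS}
If moreover $F$ is primitive, then the $\gamma\in\Gamma$ for which $F_1(\gamma),\dots,F_r(\gamma)$ are all irreducible are Zariski dense in $G$.
\end{cor}

Bourgain, Gamburd, and Sarnak conjectured in \cite[\S1]{BGS} that the corresponding statement over $\mathbb Z$ holds for Zariski dense groups of integral points of simply connected simple groups. Their conjecture contains Schinzel's Hypothesis H. The affine sieve of \cite{BGS,SGS} gives Zariski dense sets on which $F$ has boundedly many prime factors, and \cite{LS,NS} give explicit bounds for arithmetic groups. Primes themselves are obtained in \cite{NS} for the entries of matrices of size at least $3$ with given determinant.

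Over a fixed finite field, the closest results we know of concern polynomials in one variable. Sawin and Shusterman \cite{SS1,SS2} count twin primes and prime values of quadratic polynomials when $q$ is large in terms of $p$. Gou, Wang, and Xu \cite{GWX} obtain the twin prime and Goldbach asymptotics for all odd $q>10^{200}$. For fixed $n$ and $q\to\infty$, polynomials of any degree in one variable are treated in \cite{Ent}.

\begin{rem}
When $\mathfrak B$ is a division algebra, one cannot approach Corollary~\ref{co:BGS} by restricting $F$ to a polynomial curve. Every morphism $\A^1\to G$ over $K$ is constant, since otherwise its leading coefficient would have norm $0$. An example is the quadric
\[
x^2-\eta y^2-t(t-1)(z^2-\eta w^2)=1,
\]
with $\eta\in\F_q$ a nonsquare.
\end{rem}

\begin{rem}
We do not treat thin groups, groups of higher rank, or small $q$. Some restriction on $p$ is to be expected, because inseparable polynomials can violate the Bateman--Horn prediction \cite{CCG}.
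\end{rem}

\subsection{From Geometry to Primes}

We write $\Lambda(f)=-\sum_{A\mid f}\mu(A)\deg A$ and sort the terms by $m=\deg A$. The terms with $m$ small compared to $n$ give the main term, by Drinfeld's Ramanujan bound. The others are handled by cohomological vanishing. The expression of $\Lambda$ through sign sheaves is taken from \cite{Saw}. Treating small $m$ separately, and disposing of large $m$ by vanishing in a range linear in $m$, is the method by which Ellenberg and Shusterman \cite[\S8]{ES} count Galois extensions of prime conductor.

To prove vanishing, we mark $s$ groups of $3d+1$ roots of $A$. Artin vanishing reduces us to the locus in a compactification where most groups have collapsed to points. There the nearby cycles are a tensor product over clusters of roots. A cluster containing a marked group contributes nothing in degree $0$, because the local monodromy always transposes two of any $3d+1$ roots.

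The tensor product formula requires that $\gamma$ can be deformed independently at the different clusters. This fails along entire boundary divisors, which are too large to be ignored on grounds of dimension. We remove them using a map to a space of lattices that has nearly equidimensional fibers in the interior and sends these divisors to a small set.

Section~\ref{s:spaces} introduces the spaces and estimates dimensions. The local and global halves of the vanishing theorem occupy Sections~\ref{s:local} and~\ref{s:global}. Section~\ref{s:betti} bounds the Betti numbers, and Section~\ref{s:primes} deduces Theorem~\ref{th:main} and Corollary~\ref{co:BGS}.

\section{Spaces, Sheaves, Dimensions}\label{s:spaces}

\subsection{The Vanishing Theorem}\label{ss:setup}

Until Section~\ref{s:primes} we work over $k=\overline{\F}_p$, with $\Ql$-sheaves. Fix a nonzero $N\in k[t]$. Fix polynomials $F_1,\dots,F_r$ over $k[t]$ in the entries of a $2\times2$ matrix $\gamma$, of positive degrees $d_i$. Put $F=\prod F_i$ and $d=\sum d_i$. We assume that $p>3d+1$, that the top homogeneous part $F_\infty$ of $F$ is not divisible by $\det$, and that $F=0$ is a geometrically reduced divisor on the quadric $\det\gamma=N$ over $k(t)$.

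Let $F_i(\gamma,x)$ be the homogenization of $F_i$. Consider the smooth variety of triples $(t,\gamma,x)$ with $\gamma\ne0$ and $\det\gamma=x^2N(t)$. For $\epsilon\in\{0,1\}$, let $\cZ_\epsilon$ be the zero set of $F$ in the fiber $x=\epsilon$, with its reduced structure. We define closed, nowhere dense subsets $\Xi_\epsilon\subset\cZ_\epsilon$. The set $\Xi_1$ is the locus where $\cZ_1$ is not smooth over the $t$-line.

A component of $\cZ_0$ that dominates the $t$-line has multiplicity at most $d<p$ in $F_\infty$. Let $y$ be a local equation for it, and apply Weierstrass preparation in $y$ at its generic point. The resulting polynomial has a tame splitting field. So after the base change $x=\rho^{d!}$ we have, \'etale locally,
\begin{equation}\label{eq:puiseux}
F=\text{unit}\cdot\prod_j(y-y_j),\qquad \rho\mid y_j,\qquad y_j-y_{j'}\text{ invertible off }\rho=0\text{ for }j\ne j',
\end{equation}
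with at most $d$ factors. We choose $\Xi_0$ so that off $\Xi_0$ this holds and $\cZ_0$ is smooth over the $t$-line.

Fix a nonzero multiple $M$ of $N$ such that, whenever $M(\alpha)\neq0$, the sets $\cZ_\epsilon$ and $\Xi_\epsilon$ have codimension at least $1$ and $2$ in the fiber $t=\alpha$, $x=\epsilon$. Let $S\subset\PP^1$ consist of $\infty$ and the roots of $M$. Fix a coset $\mathcal C$ of a $k[t]$-submodule of $\Mat_2(k[t])$ containing $M\Mat_2(k[t])$, and assume that $F(\gamma)\ne0$ for all $\gamma\in\mathcal C$. Implied constants may depend on all these data.

Let $X_n$ be the variety of $\gamma\in\mathcal C$ of degree exactly $n$ with $\det\gamma=N$. For $\mathbf m=(m_1,\dots,m_r)$ put
\[
X_{n,\mathbf m}=\{(\gamma,A_1,\dots,A_r):\gamma\in X_n,\ A_i\text{ monic of degree }m_i,\ A_i\mid F_i(\gamma),\ (A_i,M)=1\},
\]
and let $\cL=\bigotimes_i\sgn(A_i)$. Set $\kappa=3d+1$.

\begin{thm}\label{th:vanishing}
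Let $s\ge0$ be an integer with $\kappa s\le\max_im_i$ and $s\le n/(10^5d^2)$. Then
\[
H^i_c(X_{n,\mathbf m},\cL)=0\qquad\text{for}\qquad i>4n-\frac{s}{64d^2}+O(1).
\]
\end{thm}

In proving this we may assume that $s$, and hence $n$, is large, and that $\kappa s\le m_1$.

\subsection{Free Matrices}

We view polynomials of degree at most $n$ as sections of $\cO(n)$ on $\PP^1$. Let $\cQ$ be the scheme of nonzero pairs $(\gamma,x)$, where $\gamma$ is a matrix of such sections, $x$ is a scalar, and $\det\gamma=x^2N$. Let $\cQ_x$ denote its fibers over the $x$-line. The projective scheme $\overline\cQ=\cQ/\mathbb G_m$ contains $\cQ_1\supset X_n$ as an open subset. We view $F_i(\gamma,x)$ as a section of $\cO(d_in+c_i)$, where $c_i$ is the largest degree of a coefficient of $F_i$. Put
\[
D=2n+3.
\]

Let $h=h(\gamma)$ be the divisor of common zeros of the entries of $\gamma$; we use the same letter for a section with this divisor. Let $\cT_\gamma$ be the kernel of the derivative $\cO(n)^4\to\cO(2n)$ of $\det$ at $\gamma$. It has rank $3$ and degree $2n+\deg h$. We call $\gamma$ \emph{$b$-free} if $H^1(\PP^1,\cT_\gamma(-b))=0$.

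Every $\gamma\in\cQ_0$ can be written as $hvw^T$, with $v,w$ nowhere vanishing vectors and $\deg h+\deg v+\deg w=n$.

\begin{lem}\label{le:free}
\begin{enumerate}
\item The scheme $\cQ$ is flat over the $x$-line, of relative dimension $D$, and $\cQ_0$ is reduced. The $\gamma\in\cQ_x$ with a given $h$ form a set of dimension at most $D-2\deg h$.
\item A point $hvw^T\in\cQ_0$ is $b$-free if $\deg v,\deg w\ge b$.
\item The points of $\cQ_1$ that are not $b$-free form a set of dimension at most $n+1+6b$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\gamma=hvw^T$, the bundle $\cT_\gamma$ consists of the matrices $v\xi^T+\xi'w^T$. It is thus a quotient of $\cO(n-\deg v)^2\oplus\cO(n-\deg w)^2$, which gives (2).

The dimension bound in (1) follows for $x=0$ by counting the parameters in $v$ and $w$. It follows for $x\ne0$ because $x=0$ is a hyperplane section of the projective scheme of solutions divisible by $h$. As $D=4(n+1)-(2n+1)$, all fibers are complete intersections and $\cQ$ is flat. The locus $h=0$ is dense in $\cQ_0$, and is smooth by (2) with $b=0$. So $\cQ_0$ is reduced.

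In (3), Serre duality gives a nonzero map $\psi\colon\cT_\gamma\to\cO(b-2)$. For traceless $\xi$ write $\psi(\xi\gamma)=\tr(\xi\phi_1)$ and $\psi(\gamma\xi)=\tr(\xi\phi_2)$. Here $\phi_1,\phi_2$ are nonzero traceless matrices of degree at most $b-2$, and $\phi_1\gamma=\gamma\phi_2$. They depend on at most $6b$ parameters. Once they are fixed, $\gamma$ lies on a plane conic over $k(t)$. Some entry is nonconstant on each component of this conic, so these $\gamma$ form a set of dimension at most $n+1$.
\end{proof}

Fix $\epsilon$ and $h$. The restriction of $\gamma/h$ to an effective divisor $Z$ is a nowhere vanishing solution of $\det=\epsilon N/h^2$ on $Z$. Such solutions, which we call \emph{jets}, form a smooth variety of dimension $3\deg Z$.

\begin{lem}\label{le:jets}
Suppose that $\deg(h+Z)\le b$. The $b$-free $\gamma\in\cQ_\epsilon$ with $h(\gamma)=h$ whose jet on $Z$ lies in a given set of codimension $c$ form a set of dimension at most $D-2\deg h-c$.
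\end{lem}

\begin{proof}
The tangent space to a fiber of the map to jets is $H^0(\cT_\gamma(-h-Z))$. It has dimension $D-2\deg h-3\deg Z$.
\end{proof}

\begin{defn}
Let $\gamma\in\cQ_\epsilon$. A point $\alpha\notin S$ with $\gamma(\alpha)\ne0$ is \emph{simple} if at $\alpha$ the graph of $\gamma$ either misses $\cZ_\epsilon$ or meets it transversally outside $\Xi_\epsilon$. Let $\Sigma(\gamma)$ be the set of all other points of $\PP^1$. The \emph{length} of $\gamma$ is
\[
\lambda(\gamma)=\sum_{\alpha\in\Sigma(\gamma)}\ord_\alpha F(\gamma,\epsilon).
\]
It is infinite if $F(\gamma,\epsilon)=0$.
\end{defn}

\begin{lem}\label{le:length}
Suppose that $E+2\lambda\le b\le n/2$. The $b$-free $\gamma\in\cQ_\epsilon$ with $\deg h\le E$ and $\lambda(\gamma)\ge\lambda$ form a set of dimension at most
\[
D-\frac{\lambda-dE}{4d}+O(1).
\]
\end{lem}

\begin{proof}
Let $\tau$ be a local parameter at $\alpha$, and write $\gamma=\tau^f\gamma_0$ with $\gamma_0(\alpha)\ne0$. Use the equation for $\det\gamma_0$ to eliminate from $F$ all monomials divisible by the product of the diagonal entries. This gives $F(\gamma,\epsilon)=\tau^a\Phi(\tau,\gamma_0)$, where $\Phi(0,\cdot)$ has degree at most $d$ and is not identically zero on the fiber over $\alpha$, an irreducible quadric.

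If $\alpha\notin S$, then $a=df$. If $\alpha\in S$, then $a\le df+O(1)$. This is clear for $\epsilon=0$. For $\epsilon=1$ and finite $\alpha$ there are only boundedly many possible $f$. For $\epsilon=1$ and $\alpha=\infty$, the equations for $\gamma_0$ agree with those for $\epsilon=0$ modulo $\tau^{\lfloor n/2\rfloor}$.

Restricting to a general conic shows that $\Phi(0,\cdot)$ vanishes to order at most $2d$ at each smooth point of the quadric. So $\Phi$ is locally a unit times a monic polynomial of degree at most $2d$ in one coordinate. If $\tau^m\mid\Phi$, then the other coordinates leave finitely many choices for the first $\lceil m/2d\rceil$ coefficients of that coordinate. Hence $\tau^m\mid F$ is a condition of codimension at least $(m-a)/2d$ on jets.

Now choose $m_\alpha\le\ord_\alpha F(\gamma,\epsilon)$, for $\alpha\in\Sigma(\gamma)$, with sum $\lambda$. The points of $S\cup h$ impose at least $\frac1{2d}(\sum m_\alpha-dE)-O(1)$ conditions, the sum being over these points. At any other point, failing to be simple is a condition of codimension at least $2$ on the jet on $2\alpha$. If $m_\alpha>0$, then after allowing $\alpha$ to move we are left with at least $\max(2,m_\alpha/2d)-1\ge m_\alpha/4d$ conditions. All these conditions concern a divisor of degree at most $2\lambda$. We conclude by Lemma~\ref{le:jets}, since $h$ depends on at most $\deg h$ parameters.
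\end{proof}

\subsection{Lattices at Infinity}

Let $L\le n/4$ be a multiple of $4$, and put $\tau=1/t$. Let $\cH$ be the projective variety, of dimension $L$, of lattices $\Lambda\subset k[[\tau]]^2$ of colength $L$. We regard $\tau^n\gamma$ as an element of $k[[\tau]]^2\otimes k[[\tau]]^2$, and define the closed subset
\[
\widehat\cQ=\{([\gamma:x],\Lambda,\Lambda')\in\overline\cQ\times\cH^2:\tau^n\gamma\in\Lambda\otimes\Lambda'\}.
\]
Let $\cH_0\subset\cH$ be the closed set of lattices that contain a nonzero vector of polynomials in $\tau$ of degree at most $L/4$.

\begin{lem}\label{le:lattices}
\begin{enumerate}
\item If $\gamma$ vanishes to order $f$ at $\infty$, the fiber of $\widehat\cQ\to\overline\cQ$ over it has dimension at most $f$. If $f=0$ the fiber is one point, and this point determines the column and row lines of $\tau^n\gamma$ modulo $\tau^L$.
\item We have $\dim\cH_0\le L/2+1$.
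\item Over $hvw^T\in\cQ_0$ we have $\Lambda\in\cH_0$ if $\deg h+\deg v\le L/4$, and $\Lambda'\in\cH_0$ if $\deg h+\deg w\le L/4$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $v\in k[[\tau]]^2$ be primitive. By the Hermite normal form, the $\Lambda$ that meet the line through $v$ in the multiples of $\tau^av$ form a set of dimension at most $a$, and a single point if $a=0$.

By the Smith normal form, $\tau^n\gamma\equiv\tau^fvw^T\bmod\tau^{2L}$ for some primitive $v,w$. It lies in $\Lambda\otimes\Lambda'$ exactly when the exponents attached to $(\Lambda,v)$ and $(\Lambda',w)$ satisfy $a+a'\le f$. This gives (1). In (2), the vectors vanishing to order $f$ depend, up to scalars, on $2(L/4-f)+1$ parameters, and the lattices containing such a vector on at most $f$. In (3), the lattice $\Lambda$ contains $hv$, and $\Lambda'$ contains $hw$.
\end{proof}

\subsection{Marked Roots}

Let $B=(\Sym^\kappa\PP^1)^s=(\PP^\kappa)^s$. Let $Y\to X_{n,\mathbf m}$ be the finite cover parametrizing factorizations $A_1=e_1\cdots e_sA_1'$ into monic polynomials with $\deg e_j=\kappa$. On $Y$ put
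\[
\cL_Y=\sgn(e_1)\otimes\cdots\otimes\sgn(e_s)\otimes\sgn(A_1')\otimes\sgn(A_2)\otimes\cdots\otimes\sgn(A_r).
\]
The sheaf $\sgn$ is the sign-isotypic part of the pushforward of $\Ql$ from the space of ordered roots. So $\cL$ is a direct summand of the pushforward of $\cL_Y$, and it suffices to prove Theorem~\ref{th:vanishing} for $H^i_c(Y,\cL_Y)$.

The map $Y\to X_n$ is quasi-finite. Let $\mathcal F$ be the sheaf on $\overline\cQ\times B$ obtained by pushing $\cL_Y$ forward with compact supports, and let $\DD$ denote Verdier duality.

\section{Local Vanishing}\label{s:local}

In this section we fix a $b$-free $\gamma\in\cQ_\epsilon$ with
\begin{equation}\label{eq:room}
2\lambda(\gamma)+2\deg h+\deg M+1\le b,
\end{equation}
and we write $\Sigma=\Sigma(\gamma)$. Nearby cycles $\Psi$ are taken for the function $x-\epsilon$. The \emph{Milnor fiber} of a pointed scheme over the $x$-line is the geometric generic fiber of its strict henselization.

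\subsection{Local Models}

The following construction is modeled on Drinfeld's proof of the Grinberg--Kazhdan theorem \cite{Dr2}. For constant coefficients, a factorization of the nearby cycles of this kind of degeneration is established in \cite{Sch}.

After a constant change of bases, we have $\ord_\alpha\gamma_{11}=\ord_\alpha h$ for all $\alpha\in\Sigma$. For $\alpha\in\Sigma$, let $\cJ_\alpha$ be the scheme parametrizing the following data:
\begin{itemize}
\item a scalar $x$;
\item effective divisors $Z_1,\dots,Z_r,H$ on $\PP^1$, with $\deg Z_i=\ord_\alpha F_i(\gamma,\epsilon)$ and $\deg H=\ord_\alpha h$;
\item a matrix $\beta$ of sections of $\cO(n)$, with $\beta_{22}$ given on the divisor $W$ below and the other entries given on $W+H$.
\end{itemize}
Here $W$ is the sum of $2\sum Z_i+H$ and the part of $\infty+\{M=0\}$ supported at $\alpha$. We require that
\[
\beta_{11}|_H=0,\qquad (\det\beta-x^2N)|_{W+H}=0,\qquad F_i(\beta,x)|_{Z_i}=0.
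\]
The second condition makes sense because of the first. The pair $(\gamma,\epsilon)$ gives a base point of $\cJ_\alpha$, at which all the divisors are supported at $\alpha$.

Let $U$ parametrize the points $(\gamma',x)\in\cQ$ together with divisors $Z_{i,\alpha}$ and $H_\alpha$ of these degrees, for all $\alpha\in\Sigma$, on which $F_i(\gamma',x)$ and $\gamma'_{11}$ respectively vanish. By Hensel's lemma, $U\to\cQ$ is \'etale at the base point.

\begin{lem}\label{le:smooth}
The map from $U$ to the fiber product of the $\cJ_\alpha$ over the $x$-line is smooth at the base point.
\end{lem}

\begin{proof}
In this proof $W$ and $H$ denote the sums over $\alpha$, so $\deg(W+H)\le b$ by \eqref{eq:room}. Let $\mathcal I\subset\cO(n)^4$ consist of the matrices whose $(2,2)$ entry vanishes on $W$ and whose other entries vanish on $W+H$. The derivative of $\det$ at $\gamma$ maps $\mathcal I$ onto $\cO(2n)(-W-H)$. At points of $\Sigma$ this is seen from the $(2,2)$ entry, and elsewhere it holds because $\gamma$ does not vanish.

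The kernel contains $\cT_\gamma(-W-H)$ with finite colength, so it has no $H^1$. Since $b$-freeness forces $b\le n+1$, it follows that $H^1(\mathcal I)=0$ and that $H^0(\mathcal I)\to H^0(\cO(2n)(-W-H))$ is onto.

By the first fact, the global matrices $\gamma'$ lifting the given $\beta$'s form an affine bundle over the fiber product near the base point. Inside it, $U$ is the zero locus of $\det\gamma'-x^2N$, a section of the vector bundle with fiber $H^0(\cO(2n)(-W-H))$. By the second fact, the fiberwise derivative of this section is onto.
\end{proof}

\subsection{Monodromy of a Cluster}

\begin{lem}\label{le:monodromy}
Let $\alpha\in\Sigma\setminus S$. The Milnor fiber of $\cJ_\alpha$ is regular and irreducible, and $\sum Z_i$ is reduced at its generic point. The points of $\sum Z_i$ can be divided into at most $3d$ blocks so that every transposition within a block belongs to the monodromy group.
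\end{lem}

\begin{proof}
Where $x\ne0$, the equation $\det\beta=x^2N$ is smooth near $\alpha$. So $\beta$ extends to the formal neighborhood of $W$ and has unobstructed deformations there, and the $Z_i$ and $H$ deform with it by Hensel's lemma. Thus the Milnor fiber is regular.

The Milnor fiber of $\cQ$ is connected. For $\epsilon=0$ this follows from Lemma~\ref{le:free}(1), as flat maps with reduced fibers are locally $0$-acyclic \cite[18.9.7]{EGA}. For $\epsilon=1$ the family is trivial. By Lemma~\ref{le:smooth} and Gabber's K\"unneth formula for nearby cycles \cite[Th\'eor\`eme 4.7]{Ill}, the Milnor fiber of $\cJ_\alpha$ is connected too, and so it is irreducible. It is now enough to verify the remaining assertions on one family of deformations of the germ of $\gamma$ at $\alpha$.

\emph{A family.} Let $\tau=t-\alpha$ and $R=k[[x-\epsilon]]$. Let $u(y),u'(y)$ be one-parameter unipotent subgroups of $\SL_2$ over $k$, linear in $y$. If $\epsilon=1$, put $\gamma_y=x\,u(y)\gamma u'(y)$. If $\epsilon=0$, write $\gamma=g_1\operatorname{diag}(\tau^f,0)g_2$ with $g_i\in\SL_2(k[[\tau]])$, and put
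\[
\gamma_y=u(y)\,g_1\begin{pmatrix}\tau^f+y&x\\-xN&0\end{pmatrix}g_2\,u'(y).
\]
In both cases $\det\gamma_y=x^2N$, and $\gamma_y$ reduces to $\gamma$ when $y=0$ and $x=\epsilon$. As $u$ and $u'$ vary, the value of $\gamma_y$ at $(y,\tau,x)=(1,0,\epsilon)$ sweeps out a dense subset of the fiber over $\alpha$. We choose them so that $F$ is nonzero at this value.

Put $\Phi(\tau,y)=F(g\gamma_yg',x)$, with $g,g'\in\SL_2(R)$ congruent to the identity. We can choose $g,g'$ so that $\Phi$ has simple roots in $y$ over $\Frac R[[\tau]]$. Indeed, $y\mapsto\gamma_y$ is a nonconstant curve of degree less than $p$, so its derivative vanishes for only finitely many $y$. The stabilizer in $\SL_2^2$ of a point of the quadric acts irreducibly on the tangent space. For any other $y$, therefore, a nontransversal intersection with the reduced divisor $F=0$ at $g\gamma_yg'$ imposes two conditions on $(g,g')$. So a general translate is transversal, and the pairs congruent to the identity are Zariski dense.

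The reduction of $\Phi(0,y)$ is a nonzero polynomial of degree at most $3d$. Hence in $R[[\tau,y]]$ the series $\Phi$ is a unit times a product of distinct irreducible distinguished polynomials in $y$, of total degree at most $3d$. Let $m=\ord_\alpha F(\gamma,\epsilon)$, and substitute
\[
y=\varphi(\tau)=a_0+a_1\tau+\dots+a_{m+3}\tau^{m+3}.
\]
By Weierstrass preparation we get a point of $\cJ_\alpha$ over $R[[a]]=R[[a_0,\dots,a_{m+3}]]$ lifting the base point. Let $\mathfrak G$ be the Galois group of the $m$ roots of $\Phi(\tau,\varphi(\tau))$. We replace $R$ by a finite extension, so that $\mathfrak G$ does not shrink under further ones. Let $C$ be the completed algebraic closure of $\Frac R$, and regard $a$ as a point of the open unit polydisc over $C$.

\emph{Multiple roots.} A multiple root gives a solution $(\tau,y,y')=(\tau,\varphi(\tau),\varphi'(\tau))$ of $\Phi=\Phi_\tau+y'\Phi_y=0$. These solutions form an analytic set of dimension at most $1$. The values of $\varphi$ and $\varphi'$ at two distinct points are independent linear functions of $a$. So a general $\varphi$ gives no multiple root, and the $\varphi$ giving two distinct multiple roots form a set of codimension at least $2$.

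\emph{Blocks.} Call two roots equivalent if they are equal or their transposition lies in $\mathfrak G$. The blocks will be the equivalence classes. Let $\Phi_1$ be one of the irreducible factors of $\Phi$, let $e$ be its degree in $y$, and let $m_1$ be the number of roots it contributes. The ring
\[
R[[a,\tau]]/\Phi_1(\tau,\varphi(\tau))\cong R[[\tau,y,a_1,\dots,a_{m+3}]]/\Phi_1(\tau,y)
\]
is a domain, so these $m_1$ roots form an orbit of $\mathfrak G$. The blocks in one orbit have equal size. We will find one of size at least $m_1/e$. The orbit then has at most $e$ blocks, and summing over the factors finishes the proof.

Choose $\tau_0\in C$ with $|\tau_0|<1$ close to $1$. On the disc $|\tau-\tau_0|<|\tau_0|$ we then have $|\Phi_1(\tau,0)|=|\tau_0|^{m_1}$, and the curve $\Phi=0$, $|y|<1$ is finite \'etale over this disc. Its degree is less than $p$, so it is a disjoint union of graphs \cite[\S6.3]{Ber}. The $e$ branches of $\Phi_1$ have no zeros on the disc, so each has constant absolute value. One of them, say $y(\tau)$, satisfies $|y(\tau)|\le|\tau_0|^{m_1/e}$.

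By Cauchy's estimate, the Taylor coefficients of $y(\tau)$ at $\tau_0$ of order less than $m_1/e$ have absolute value less than $1$. The corresponding Taylor polynomial is therefore a point of our polydisc, at which $\tau_0$ is a root of some multiplicity $j$ with $m_1/e\le j\le m$. Near this point, the $j$ roots close to $\tau_0$ are those of $\varphi(\tau)-y(\tau)$, and the resulting map to monic polynomials of degree $j$ is smooth. So any two of them are exchanged by the inertia along a branch of the discriminant. At a general point of that branch there is no other multiple root, so the inertia acts by a transposition. These $j$ roots thus lie in one block.
\end{proof}

\subsection{Stalks}

\begin{prop}\label{pr:local}
Let $e=(e_1,\dots,e_s)\in B$. Suppose there are $\nu$ distinct points $\alpha\notin S$ such that $e_j=\kappa\alpha$ for some $j$. Then the stalk of $(\DD\mathcal F)[-2D]$ at $([\gamma:\epsilon],e)$ vanishes in degrees less than $\nu$.
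\end{prop}

\begin{proof}
The sheaf $\mathcal F$ is supported on the set where $F_1$ vanishes on $\sum e_j$, and this set is finite over a neighborhood of $[\gamma:\epsilon]$. We may assume it contains our point. We pull back to an \'etale neighborhood in $U$, take the piece of this set through $e$, and push forward to get a sheaf $\mathcal F_e$ on $U$.

It suffices to show that the stalk of $\Psi(\DD\mathcal F_e)$ vanishes in degrees less than $\nu-2D$, the dual now being taken on the generic fiber. For $\epsilon=1$ this is because scaling trivializes the family. For $\epsilon=0$ the sheaf $\mathcal F$ is extended by zero from $x\ne0$, so the stalk of its dual is the cohomology of the inertia group with coefficients in these nearby cycles.

Near a simple point, the roots of $F$ are distinct and rational over the Milnor fiber; for $\epsilon=0$ this is \eqref{eq:puiseux}. Sort the roots of the $e_j$, of $A_1'$, and of $A_2,\dots,A_r$ according to the points they specialize to. We find that on the Milnor fiber $\mathcal F_e$ is a direct sum of pullbacks of sheaves $\boxtimes_{\alpha\in\Sigma}\mathcal F_\alpha$. Here $\mathcal F_\alpha$ is the pushforward to $\cJ_\alpha$ of a product of sign sheaves, from a scheme of subdivisors of the $Z_i$ with prescribed degrees. For $\alpha\in S$ we also impose the conditions at $\alpha$ in the definition of $X_{n,\mathbf m}$.

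Let $D_\alpha$ be the dimension of the Milnor fiber of $\cJ_\alpha$. The sum of the $D_\alpha$ and of the relative dimension in Lemma~\ref{le:smooth} is at most $D$. Each $\Psi(\DD\mathcal F_\alpha)$ lies in degrees at least $-2D_\alpha$. By the K\"unneth formula, it remains to show that it vanishes in degree $-2D_\alpha$ at the base point when $\alpha\notin S$ and $e_j=\kappa\alpha$. Such an $\alpha$ does lie in $\Sigma$, since $F$ has order at most $d$ at a simple point.

On the open part of the Milnor fiber where $\sum Z_i$ is reduced, $\mathcal F_\alpha$ is a self-dual local system, and the group in question is its space of invariants. Its fiber is a direct sum of lines, permuted by the monodromy, one for each choice of the subdivisors. For any such choice, two of the $\kappa=3d+1$ points of $e_j$ lie in the same block of Lemma~\ref{le:monodromy}. Their transposition preserves the corresponding line and acts on it by $-1$. So there are no nonzero invariants.
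\end{proof}

\section{Global Vanishing}\label{s:global}

\subsection{Perverse Estimates}

We use the following facts from \cite[\S\S4.1, 4.2]{BBD}.
\begin{enumerate}
\item[(P1)] The dual of a sheaf whose support has dimension at most $a$ lies in $\pD^{\ge-a}$ and in $D^{\ge-2a}$.
\item[(P2)] If the fibers of $f$ have dimension at most $a$, then $Rf_*$ maps $\pD^{\ge0}$ to $\pD^{\ge-a}$.
\item[(P3)] If $f$ is affine, then $Rf_!$ preserves $\pD^{\ge0}$. This is Artin vanishing.
\item[(P4)] Restriction to a closed set locally defined by $a$ equations maps $\pD^{\ge0}$ to $\pD^{\ge-a}$. So does restriction to its complement followed by extension by zero.
\item[(P5)] The cohomology of an object of $\pD^{\ge a}$ with supports in a closed set $Z$ vanishes in degrees less than $a-\dim Z$.
\end{enumerate}

Let $\Delta\subset\Sym^\kappa\PP^1=\PP^\kappa$ be the set of divisors $\kappa\alpha$. Since $p>\kappa$, it is a rational normal curve, and hence the common zero set of $\kappa-1$ forms \cite{RV}. Its complement is thus covered by $\kappa-1$ affine open sets. Consider pushing a complex forward with compact supports along a factor $\PP^\kappa$, after restricting it to $\Delta$ or to $\PP^\kappa\setminus\Delta$. By (P2)--(P4) and Mayer--Vietoris,
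\begin{equation}\label{eq:loss}
\text{a perverse lower bound drops by at most $\kappa$ for $\Delta$, and by at most $\kappa-2$ for $\PP^\kappa\setminus\Delta$.}
\end{equation}

\subsection{Proof of the Vanishing Theorem}

\begin{proof}[Proof of Theorem~\ref{th:vanishing}]
Put
\[
\sigma=\lfloor s/8\kappa\rfloor,\qquad E=3\kappa s,\qquad b=25dE,\qquad L=8b,
\]
so that $L\le n/40$. We call a degree \emph{low} if it is less than $s/(64d^2)-O(1)$.

By Lemma~\ref{le:lattices}(1), the map $\widehat\cQ\to\overline\cQ$ is proper and is bijective over $X_n$. Let $\widehat{\mathcal F}$ be the pullback of $\mathcal F$ to $\widehat\cQ\times B$, and put $\cK=(\DD\widehat{\mathcal F})[-2D]$. Then $\cK\in\pD^{\ge D}$, and $\cK$ pushes forward to $(\DD\mathcal F)[-2D]$ on $\overline\cQ\times B$. The group $H^i(\widehat\cQ\times B,\cK)$ is dual to $H^{2D-i}_c(Y,\cL_Y)$, so we must show that it vanishes in low degrees.

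For $J\subset\{1,\dots,s\}$, let $B_J\subset B$ be the set where $e_j\in\Delta$ exactly when $j\in J$. A subscript $J$ on a complex denotes restriction to the preimage of $B_J$, followed by extension by zero. It suffices to show that each $\cK_J$ has no cohomology in low degrees.

\emph{Step 1: the map to lattices and marks.} Let $\pi\colon\widehat\cQ\times B\to\cH^2\times B$ be the projection. On $X_n$ the divisor $h$ takes boundedly many values. By Lemmas~\ref{le:free}(3) and~\ref{le:length}, there is an open set $X'\subset X_n$ of $2L$-free matrices of length at most $\sigma$, whose complement has dimension at most $D-\sigma/4d+O(1)$.

Define $\cK'$ in the same way as $\cK$, using only the part of $Y$ over $X'$. By (P1), the fiber of $\cK\to\cK'$ has no cohomology sheaves in low degrees. This property survives restriction, extension by zero, and cohomology with supports. We may therefore use $\cK'$ in place of $\cK$ whenever it is convenient.

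Fix a point of $\cH^2\times B$ in the image of the part of $Y$ over $X'$. The two lattices impose $2L$ conditions on the jet of $\gamma$ on $L\infty$. The divisor $\sum e_j$ contains at least $\kappa s-\sigma$ distinct points outside $S$, and each imposes one condition. By Lemma~\ref{le:jets}, the fiber has dimension at most $D-2L-\kappa s+\sigma$. So (P1) and (P2) give
\begin{equation}\label{eq:push}
R\pi_*\cK'\in\pD^{\ge2L+\kappa s-\sigma}.
\end{equation}

\emph{Step 2: the case $s-|J|>\sigma$.} By \eqref{eq:push} and (P2), the pushforward of $\cK'$ to $B$ lies in $\pD^{\ge\kappa s-\sigma}$. By \eqref{eq:loss}, the cohomology of $\cK'_J$ vanishes in degrees less than $2(s-|J|)-\sigma$. This includes all low degrees.

From now on we assume that $s-|J|\le\sigma$.

\emph{Step 3: an open set without low cohomology.} Define closed subsets of $\overline\cQ$ as follows:
\begin{itemize}
\item $V_1$ is the set where $\deg h\ge E$;
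\item $V_2$ is the set of $[hvw^T:0]$ with $\min(\deg v,\deg w)\le b$;
\item $V_3$ is the closure of the set of points outside $V_1\cup V_2$ that are not $b$-free, or all of whose representatives in $\cQ_0\cup\cQ_1$ have length at least $10dE$.
\end{itemize}
Lemmas~\ref{le:free} and~\ref{le:length} give $\dim V_3\le D-2E+O(1)$. Let $V_B$ be the closed subset of $\overline{B_J}$ where the $e_j$ with $j\in J$ are supported on $S$ and at most $s/2$ further points. Then $\dim V_B\le s/2+\kappa\sigma$.

Let $\Omega\subset\widehat\cQ\times B$ be the preimage of $(\overline\cQ\setminus(V_1\cup V_2\cup V_3))\times(B\setminus V_B)$. Every point outside $V_1\cup V_2\cup V_3$ has a $b$-free representative satisfying \eqref{eq:room}. Proposition~\ref{pr:local} and proper base change give
\begin{equation}\label{eq:omega}
H^i(\Omega,\cK_J)=0\qquad\text{for }i<s/2.
\end{equation}

\emph{Step 4: removing the complement.} Let $T_1\subset\widehat\cQ\times B$ be the preimage of $V_1\cup V_3$. For a given $h$, Lemma~\ref{le:free}(1) imposes $2\deg h$ conditions. The finite points of $h$ and the fiber in Lemma~\ref{le:lattices}(1) together give back at most $\deg h$ parameters. Over $V_3\setminus V_1$ the fibers have dimension less than $E$. Hence
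\[
\dim T_1\le D-E+\kappa s+O(1)=D-2\kappa s+O(1).
\]
By (P4) we have $\cK_J\in\pD^{\ge D-\kappa s}$. By (P5), $\cK_J$ has no low cohomology with supports in $T_1$, or in any closed subset of $T_1$.

Let $T_2$ be the preimage under $\pi$ of
\[
(\cH_0\times\cH\times B)\cup(\cH\times\cH_0\times B)\cup(\cH^2\times V_B).
\]
By Lemma~\ref{le:lattices}(2), this union has dimension at most $2L+s/2+\kappa\sigma$. By \eqref{eq:push} and (P4),
\[
R\pi_*\cK'_J=(R\pi_*\cK')_J\in\pD^{\ge2L+s-\sigma}.
\]
Applying (P5) on $\cH^2\times B$, we see that $\cK'_J$ has no cohomology with supports in $T_2$ in degrees less than $s/2-(\kappa+1)\sigma$, which is at least $s/4$. So $\cK_J$ has none in low degrees.

By Mayer--Vietoris, $\cK_J$ has no low cohomology with supports in $T_1\cup T_2$. Restriction to the complement of $T_1\cup T_2$ is therefore injective in low degrees. By Lemma~\ref{le:lattices}(3) and the inequality $b+E\le L/4$, the preimage of $V_2\setminus V_1$ lies in $T_2$. So this complement is contained in $\Omega$, and the restriction map factors through the groups \eqref{eq:omega}. Thus $\cK_J$ has no cohomology in low degrees.
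\end{proof}

\section{Bounds on Betti Numbers}\label{s:betti}

\subsection{Sign Coefficients}

Wan and Zhang \cite[\S1.1]{WZ} prove that a closed subset $V\subset\A^a_k$ defined by any number of equations of degree at most $e$ satisfies
\begin{equation}\label{eq:WZ}
\sum_i\dim H^i_c(V,\Ql)<3(24e+12)^a.
\end{equation}
Their estimates are also applied to sign coefficients in \cite{GWX}. We pass to sign coefficients by Lieberman's trick of letting a power map act.

\begin{lem}\label{le:betti}
There is a constant $C_d$, depending only on $d$, such that
\[
\sum_i\dim H^i_c(X_{n,\mathbf m},\cL)=O(C_d^{\,n}).
\]
\end{lem}

\begin{proof}
Put $m=\sum m_i$; we may assume that $m\le dn+O(1)$. Let $f\colon T\to X_{n,\mathbf m}$ be the smooth group scheme with fibers $\prod_i(k[t]/A_i)^\times$. If the $A_i$ have $j_1,\dots,j_r$ distinct roots, the fiber is the product of a torus of dimension $j=\sum j_i$ and a unipotent group of dimension $m-j$. Its compactly supported cohomology begins in degree $2m-j$. It follows that $R^mf_!\Ql=\cL$.

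Squaring on $T$ is \'etale, and its trace map acts on $R^af_!\Ql$ by $2^{2m-a}$. These scalars are distinct, so the Leray spectral sequence degenerates. The sum in the lemma is thus at most $\sum_i\dim H^i_c(T,\Ql)$.

We introduce variables for the quotients $F_i(\gamma)/A_i$, for the inverses of the $A_i$ modulo $M$, and for the polynomials in relations $u_iu_i'=1+A_iv_i$ with $\deg u_i,\deg u_i'<m_i$. This exhibits $T$ as the difference of two closed sets, given by $\deg\gamma\le n$ and $\deg\gamma<n$. They are defined by equations of degree at most $d+1$ in at most $(4d+4)n+O(1)$ variables. Now apply \eqref{eq:WZ}.
\end{proof}

\section{Primality of Values}\label{s:primes}

\subsection{Congruence Classes}

We return to the setting of Theorem~\ref{th:main}. For a nonzero $Q\in\F_q[t]$, let $\Gamma(Q)$ be the kernel of reduction modulo $Q$ in $\mathfrak O^1$.

\begin{lem}\label{le:ramanujan}
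There is a $c>0$ such that, uniformly in $Q$ and $n\ge1$, each coset of $\Gamma(Q)$ in $\mathfrak O^1$ contains
\[
\frac{c\,q^{2n}}{[\mathfrak O^1:\Gamma(Q)]}+O(nq^n)
\]
elements with $\|\gamma\|=q^n$.
\end{lem}

\begin{proof}
The orthogonal complement of the constants in $L^2(\Gamma(Q)\backslash\SL_2(K_\infty))$ is tempered. This follows from Drinfeld's proof of the Ramanujan conjecture \cite{Dr1}, the Jacquet--Langlands correspondence \cite{JL}, and strong approximation.

Give the compact group $\{\|g\|=1\}$ volume $1$. Convolution with the indicator function of $\{\|g\|=q^n\}$ acts on constants by $(q+1)q^{2n-1}$, and has norm $O(nq^n)$ on tempered representations. The count is a matrix coefficient of this operator between the periodizations of two translates of the compact group. These periodizations have bounded norm, because $\Gamma(Q)$ is normal in the discrete group $\mathfrak O^1$.
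\end{proof}

We now place ourselves in the setting of \S\ref{ss:setup}. By Tsen's theorem there is an isomorphism $\mathfrak B\otimes k(t)\cong\Mat_2(k(t))$. Maximal orders at $\infty$ are conjugate, so we can choose it to preserve $\|\cdot\|$. Choose a nonzero $N_0\in\F_q[t]$ with
\[
N_0\mathfrak O_k\subset\Mat_2(k[t])\subset N_0^{-1}\mathfrak O_k,\qquad \mathfrak O_k=\mathfrak O\otimes_{\F_q}k.
\]
We use $N_0\gamma$ as our matrix, take $N=N_0^2$, and clear denominators in representatives of the $F_i$ of least degree. Minimality of the degree means that $\det\nmid F_\infty$. The divisor $F=0$ is geometrically reduced, since the geometric multiplicity of an integral component is a power of $p$ and is at most $2d$.

Let $M_0\in\F_q[t]$ be nonconstant and sufficiently divisible. Then $\Gamma\supset\Gamma(M_0)$, and away from $M_0$ the order $\mathfrak O$ is a matrix algebra and the $F_i$ have integral coefficients. Moreover $M=N_0^2M_0$ satisfies the conditions of \S\ref{ss:setup}, and the residues of the $F_i(\gamma)$ at the roots of $M_0$ depend only on $\gamma$ modulo $M_0\mathfrak O_k$. Call a coset of $\Gamma(M_0)$ in $\Gamma$ \emph{admissible} if all these residues are nonzero. The elements of norm $q^n$ in an admissible coset are the $\F_q$-points of a variety that becomes $X_{n+\deg N_0}$ over $k$.

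\subsection{Proofs of the Arithmetic Results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $V$ be a fixed proper subvariety of $G$. Apply Lemma~\ref{le:ramanujan} modulo a prime $P$ of degree $\lfloor n/3\rfloor$. The variety $V$ has $O(|P|^2)$ points modulo $P$, so
\begin{equation}\label{eq:thin}
\#(\Gamma_n\cap V)=O(nq^{5n/3}).
\end{equation}
On a coset that is not admissible, some $F_i(\gamma)$ can be irreducible only by taking one of finitely many values. These cosets are negligible by \eqref{eq:thin}. So fix an admissible coset, and let $\gamma$ run over its elements of norm $q^n$. There are $c_0q^{2n}+O(nq^n)$ of them, with $c_0$ independent of the coset.

\emph{Prime powers.} If $F_i(\gamma)$ is a constant times a proper prime power, then all its finite roots are multiple, so $\lambda(N_0\gamma)\ge n$. The same holds on each variety $F_i(\gamma)=cy^2z^3$, with $c$ a scalar and $y,z$ monic of given degrees. Lemmas~\ref{le:free}(3) and~\ref{le:length}, with $b=\lfloor n/10\rfloor$ and $\lambda=\lfloor n/30\rfloor$, bound the dimension of these varieties by $2n-n/120d+O(1)$. By \eqref{eq:WZ} and the trace formula, they have $O(C^nq^{2n-n/120d})$ rational points, where $C$ depends only on $d$. For $q$ large we may therefore replace the sum in the theorem by
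\[
\sum_\gamma\prod_i\Lambda(F_i(\gamma))=(-1)^r\sum_{\mathbf m}m_1\cdots m_r\,T(\mathbf m),\qquad
T(\mathbf m)=\sum_\gamma\prod_i\sum_{\substack{A_i\mid F_i(\gamma)\\ \deg A_i=m_i}}\mu(A_i).
\]
Here the $A_i$ are monic, and there are $O(n^r)$ relevant $\mathbf m$.

\emph{Large divisors.} Suppose that $\max m_i>n/8r$. The trace of Frobenius on $\sgn$ at $A$ is $(-1)^{\deg A}\mu(A)$. So up to sign $T(\mathbf m)$ is the sum of the traces of $\cL$, a sheaf of weight $0$. Apply Theorem~\ref{th:vanishing} with $s=\lfloor n/(10^5d^2)\rfloor$. The trace formula, Deligne's bound \cite{Del}, and Lemma~\ref{le:betti} give
\[
T(\mathbf m)=O\big(C_d^{\,n}\,q^{2n-s/(128d^2)}\big).
\]
We have $s/(128d^2)\ge7\delta n-1$. If $q$ is large in terms of $d$, these terms thus contribute $O(q^{(2-\delta)n})$.

\emph{Small divisors.} For $P\nmid M_0$ and $I\subset\{1,\dots,r\}$, let $g_P(I)$ be the proportion of points of $G$ modulo $P$ at which $F_i=0$ for all $i\in I$. Put
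\[
\mathcal E(u_1,\dots,u_r)=\prod_{P\nmid M_0}\sum_I(-1)^{|I|}g_P(I)\prod_{i\in I}u_i^{\deg P}=\sum_{\mathbf m}a_{\mathbf m}u_1^{m_1}\cdots u_r^{m_r}.
\]
We apply Lemma~\ref{le:ramanujan} and strong approximation modulo $M_0\operatorname{lcm}(A_1,\dots,A_r)$. With $m=\sum m_i$, there are at most $q^m$ tuples $(A_i)$ and at most $q^{3m}$ classes for each. So for $\max m_i\le n/8r$,
\[
T(\mathbf m)=c_0q^{2n}a_{\mathbf m}+O(nq^{3n/2}).
\]

Let $K_i$ be the algebraic closure of $K$ in the function field of $F_i=0$. Let $\rho_i(P)$ count the primes of $K_i$ of residue degree $1$ over $P$. The Lang--Weil estimate gives
\[
g_P(\{i\})=\frac{\rho_i(P)}{|P|}+O(|P|^{-3/2}),\qquad g_P(I)=O(|P|^{-2})\quad\text{for }|I|\ge2.
\]
Hence $\mathcal E=\mathcal E_0\prod_i\zeta_i(u_i/q)^{-1}$, where $\zeta_i(q^{-z})$ is the zeta function of $K_i$ at $z$, and the Euler product $\mathcal E_0$ converges absolutely for $|u_i|\le q^{1/3r}$. By Weil's theorem, $\zeta_i(u/q)^{-1}$ is holomorphic for $|u|<q^{1/2}$, with a simple zero at $u=1$. Therefore $a_{\mathbf m}=O(q^{-m/3r})$, and extending the sum to all $\mathbf m$ introduces an acceptable error. The main term is $c_0q^{2n}$ times
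\[
(-1)^r\frac{\partial^r\mathcal E}{\partial u_1\cdots\partial u_r}(1,\dots,1)=\lim_{u\to1^-}\frac{\mathcal E(u,\dots,u)}{(1-u)^r}.
\]
We have $1-u=\prod_P(1-u^{\deg P}/|P|)$. By Abel's theorem, the limit equals
\[
\prod_{P\mid M_0}\left(1-\frac1{|P|}\right)^{-r}\ \prod_{P\nmid M_0}\left(1-\frac1{|P|}\right)^{-r}\sum_I(-1)^{|I|}g_P(I).
\]
This product, ordered by degree, converges by the prime number theorem for the $K_i$, and it is nonzero unless a factor vanishes. The inner sum is the proportion of points modulo $P$ at which $F\ne0$. Summing over the admissible cosets gives $\mathfrak S\cdot\#\Gamma_n+O(nq^n)$, and shows that $\mathfrak S>0$ when $F$ is primitive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:BGS}]
If these $\gamma$ lay in a proper subvariety, then by \eqref{eq:thin} the sum in Theorem~\ref{th:main} would be $O(n^{r+1}q^{5n/3})$. This contradicts $\mathfrak S>0$.
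\end{proof}

\end{document}
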